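\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\theoremstyle{definition}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}

\newcommand{\op}{\mathrm{op}}
\newcommand{\Ent}{\mathrm{Ent}}
\newcommand{\dir}{\mathrm{dir}}

\begin{document}
\title{A Haagerup Inequality for Manifolds and Polyhedra of Nonpositive Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study convolution operators on the fundamental group of a complete nonpositively curved manifold with positive injectivity radius, or of a finite nonpositively curved polyhedron.
We prove the rapid decay inequality up to a factor $N^{C/\log\log N}$, where $N$ is the size of the support.
For manifolds, $C$ depends only on the dimension, and neither compactness nor a lower curvature bound is needed.
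In particular, for finitely generated groups the constant on the word ball of radius $R$ is $\exp(O(R/\log R))$.
We also bound return probabilities from below and show that these groups are exact.
Rapid decay itself is not proved.
\end{abstract}

\section{Introduction}
Let $\Gamma$ be a discrete group.
For a finitely supported function $f\colon\Gamma\rightarrow\mathbb C$, let $\|f\|_{\op}$ be the norm of convolution by $f$ on $\ell^2(\Gamma)$.
A finitely generated group has {\it rapid decay} if there is a polynomial $P$ such that
$$\|f\|_{\op}\le P(R)\|f\|_2$$
whenever $f$ is supported in the word ball of radius $R$.
The Cauchy--Schwarz inequality gives the same bound with $N^{1/2}$ in place of $P(R)$, where $N$ is the size of the support.

Rapid decay was discovered by Haagerup \cite{Haagerup} for free groups.
It holds for hyperbolic groups \cite{Jolissaint, Harpe}, for cocompact lattices in $\mathrm{SL}_3$ over a local field \cite{RRS, Lafforgue}, and for groups acting geometrically on $\mathrm{CAT}(0)$ cube complexes \cite{CR}.
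Valette \cite[Conjecture 7]{Valette} conjectured it for groups acting geometrically on symmetric spaces and affine buildings.
For the fundamental group of a general closed manifold or finite polyhedron of nonpositive curvature, it is an open problem.
See \cite{Chatterji} for a survey.

Two recent papers are the closest to ours.
The preprint \cite{Decay} proves that the best constant on the ball of radius $R$ is $e^{o(R)}$ for cocompact lattices of higher rank, and gives a similar result for $\mathrm{CAT}(0)$ groups.
Peteranderl and Stadler \cite{PS} prove that every $\mathrm{CAT}(0)$ group is exact.

In this paper, we give an explicit bound, which does not require the action to be cocompact.
Let $X$ be one of the following spaces:
\begin{enumerate}[(a)]
\item a simply connected complete Riemannian manifold of nonpositive sectional curvature;
\item a locally finite $\mathrm{CAT}(0)$ complex, piecewise Euclidean or piecewise hyperbolic, whose group of cellular isometries is cocompact.
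\end{enumerate}
Let $\Gamma$ act on $X$ by isometries, and fix $o\in X$.
We assume that
$$\nu=\sup_{x\in X}\#\{g\in\Gamma\mid d(x,gx)\le 1\}$$
is finite.
This holds for every proper cocompact action.
After rescaling, it holds with $\nu=1$ for the fundamental group of a complete manifold of nonpositive curvature whose injectivity radius has a positive lower bound.
We say that a subset of $\Gamma$ has {\it displacement at most $r$} if $d(o,go)\le r$ for all its elements $g$.

\begin{theo}
\label{main}
There is a constant $C$, depending only on $\dim X$ in case (a) and only on $X$ in case (b), with the following property.
Let $N\geq 16$.
If the support of $f\colon\Gamma\rightarrow\mathbb C$ has at most $N$ elements and displacement at most $r$, then
$$\|f\|_{\op}\le \bigl(\nu(2+r)\bigr)^{C}\,N^{C/\log\log N}\,\|f\|_2.$$
\end{theo}

If $\Gamma$ is finitely generated, then on the word ball of radius $R$ we have $r=O(R)$ and $\log N=O(R)$.
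So the constant is $\exp(O(R/\log R))$.
Theorem \ref{main} falls short of rapid decay by the factor $N^{C/\log\log N}$, which we have not been able to remove.
The problem of rapid decay for these groups therefore remains open.

The same method gives two further results.
For manifolds, the second extends the exactness theorem of \cite{PS} to non-compact quotients with unbounded curvature.

\begin{theo}
\label{second}
Let $X$ and $\Gamma$ be as above.
\begin{enumerate}[(i)]
\item Let $\mu$ be a symmetric probability measure on $\Gamma$ whose support has at most $N$ elements ($N\geq 16$) and displacement at most $r$.
Then, for all integers $t\geq 1$,
$$\mu^{*2t}(1)\geq \bigl(\nu(2+r)\bigr)^{-C}\,N^{-Ct^{1/3}}\,\|\mu\|_{\op}^{2t},$$
where $C$ has the same dependence as in Theorem \ref{main}.
\item The group $\Gamma$ is exact.
\end{enumerate}
\end{theo}

Let us outline the proof.
We maximize the quadratic form of a convolution operator on the unit sphere of $\ell^{2-\lambda}$.
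The maximizer defines a Markov chain with spectral gap at least $\lambda$.
Next we find a point $z\in X$ and boundedly many sets, each of definite mass, such that any path visiting all of them surrounds $z$.
The chain can make such a visit in $O(\lambda^{-1/2})$ steps.
A given path surrounds only polynomially many translates of $z$, and this gives a Hilbert--Schmidt estimate.
Finally, we compare this estimate over about $\log\log N$ time scales.

Several ingredients are borrowed.
Counting by means of a center goes back to \cite{Haagerup} and was axiomatized by Sapir \cite{Sapir}.
The point $z$ is a majority equilibrium in the sense of Greenberg \cite{Greenberg}; compare Rusciano's Riemannian centerpoints \cite{Rusciano}.
The passage from an extremal function to a spectral gap follows Rothaus \cite{Rothaus}, and the use of Chebyshev polynomials follows \cite{Carne, CFM}.

\section{Definitions and Preliminary Results}

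\subsection{Spaces of Directions}
We refer to \cite{BH} for $\mathrm{CAT}(0)$ geometry.
For $z\in X$, let $\Sigma_z$ be the space of directions of geodesics issuing from $z$, with the angle metric $\angle$.

\begin{defi}
\label{localtype}
A proper $\mathrm{CAT}(0)$ space has {\it finite local type} if it has finite covering dimension $n$, and if every $\Sigma_z$ is isometric to a member of a fixed finite list of finite piecewise spherical simplicial complexes.
Here the path metric of a complex is truncated at $\pi$.
\end{defi}

The spaces in the introduction have finite local type.
In case (a), the list consists of one round sphere.
In case (b), $\Sigma_z$ is the join of a sphere with the link of the open cell containing $z$; see \cite[Chapter I.7]{BH}.
From now on, $X$ is any space of finite local type.
The letter $C$ denotes positive constants, which may change from line to line and depend only on $n$ and the list.

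Let $\Sigma$ be a complex in the list.
We realize it in a Euclidean space by sending its vertices to basis vectors.
In a simplex whose spherical vertices are $v_i$, the point with barycentric coordinates $t_i$ corresponds to $\sum t_iv_i/|\sum t_iv_i|$.

\begin{lemm}
\label{semialg}
The set $\{(u,v)\in\Sigma^2\mid \angle(u,v)<\pi/2\}$ is semialgebraic.
\end{lemm}
\begin{proof}
By \cite[I.7.24, I.7.28]{BH}, there is an integer $J$ with the following property.
We have $\angle(u,v)<\pi/2$ if and only if $u$ and $v$ are joined by at most $J$ consecutive segments, each lying in one simplex, whose lengths $\theta_j\in[0,\pi)$ have sum less than $\pi/2$.
Both $\cos\theta_j$ and $\sin\theta_j$ are semialgebraic functions of the endpoints.
The sum is less than $\pi/2$ if and only if every partial product $e^{i\theta_1}\cdots e^{i\theta_j}$ has positive real part.
So the lemma follows from the Tarski--Seidenberg theorem.
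\end{proof}

We will use two results from combinatorial geometry.
The first is the $\varepsilon$-net theorem \cite{HW}, which applies because semialgebraic families have finite VC dimension.
The second is the density theorem of \cite[Section 8]{FGLNP}, with finite multisets written as measures.

\begin{theo}
\label{cited}
Let $\Omega\subset\mathbb R^d$ be semialgebraic.
Below, $\mu$ is any finitely supported probability measure on $\Omega$ with rational weights.
\begin{enumerate}[(i)]
\item Let $(R_v)_v$ be a semialgebraic family of subsets of $\Omega$, and let $\alpha>0$.
There is an integer $m$, independent of $\mu$, such that with probability at least $1/2$ a sample of $m$ independent points meets every $R_v$ with $\mu(R_v)\geq\alpha$.
\item Let $E\subset\Omega^m$ be semialgebraic.
There is $c>0$, independent of $\mu$, such that if $\mu^{\otimes m}(E)\geq 1/2$, then $E$ contains a product $B_1\times\cdots\times B_m$ with $\mu(B_i)\geq c$ for all $i$.
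\end{enumerate}
\end{theo}

We also recall the basic properties of barycenters \cite[Section 6]{Sturm}.
Let $q_1,\ldots,q_J\in X$, and let $w$ be a probability vector.
The barycenter $\mathrm{bar}(w)$ of $\sum w_j\delta_{q_j}$ depends continuously on $w$ and lies in the closed convex hull of the $q_j$.
For every $x\in X$, it satisfies
\begin{equation}
\label{jensen}
d(\mathrm{bar}(w),x)\le\sum_j w_j\,d(q_j,x).
\end{equation}

\subsection{Convolution Operators}
\label{operators}
Let $S\subset\Gamma$ be a finite symmetric set containing $1$, of displacement at most $r$.
We fix a real number $H\geq 4$ with $|S|\le e^H$, and set
$$\ell=\log\bigl(\nu(2+r)\bigr).$$

\begin{defi}
Let $V\subset\Gamma$ be finite.
An {\it $S$-matrix} on $V$ is a nonzero symmetric positive semidefinite matrix $A$ with nonnegative entries, such that $A(x,y)=0$ unless $x^{-1}y\in S$.
\end{defi}

We call a function $f$ {\it normalized} if it is supported in $S$ and has the form $f=u^**u$, where $u\geq 0$ is finitely supported, $\|u\|_{\op}=1$ and $u^*(g)=u(g^{-1})$.
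Then
$$f(x^{-1}y)=\sum_{g}u(gx)u(gy)$$
is the kernel of a positive operator of norm $1$ on $\ell^2(\Gamma)$.
Its restriction to a non-empty finite set $V$ is an $S$-matrix, whose norm tends to $1$ as $V$ exhausts $\Gamma$.
Let $\sigma$ be the spectral measure of this operator at $\delta_1$, and set
$$\Delta(t)=-\frac12\log\int_0^1 y^{2t}\,d\sigma(y)\qquad(t>0).$$
The function $\Delta$ is nonnegative and nondecreasing, and it is concave by H\"older's inequality.
For an integer $t\geq 1$, we have $\|f^{*t}\|_2=e^{-\Delta(t)}$.
Our goal is to bound $\Delta$ from above.

\section{Surrounded Points}

\subsection{The Number of Surrounded Points}
\begin{defi}
A tuple $(x_1,\ldots,x_m)$ of points of $X$ {\it surrounds} $z\in X$ if for every $q\in X$ there is an index $i$ with
$$d(q,x_i)^2\geq d(z,x_i)^2+d(z,q)^2.$$
A tuple $(g_1,\ldots,g_m)$ in $\Gamma$ surrounds $z$ if $(g_1o,\ldots,g_mo)$ does.
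\end{defi}

\begin{lemm}
\label{count}
Let $z\in X$, and let $g_1,\ldots,g_m\in\Gamma$ satisfy $d(g_io,g_jo)\le D$ for all $i,j$.
Then there are at most $\nu(1+D^2)^m$ elements $x\in\Gamma$ such that $(xg_1,\ldots,xg_m)$ surrounds $z$.
\end{lemm}
\begin{proof}
Let $Z$ be the set of points surrounded by $(g_1,\ldots,g_m)$.
We have to count the $x$ with $x^{-1}z\in Z$.
Taking $q=g_jo$ in the definition, we get $d(w,g_jo)\le D$ for all $w\in Z$ and all $j$.
So the vector $(\lfloor d(w,g_io)^2\rfloor)_i$ takes at most $(1+D^2)^m$ values on $Z$.
If $w,w'\in Z$ give the same vector, then for some $i$ we have
$$d(w,w')^2\le d(w',g_io)^2-d(w,g_io)^2<1.$$
Since $d(x^{-1}z,y^{-1}z)=d(z,xy^{-1}z)$, each vector accounts for at most $\nu$ elements.
\end{proof}

\subsection{The Choice of a Center}
The next lemma adapts Greenberg's theorem \cite{Greenberg} to $\mathrm{CAT}(0)$ spaces.

\begin{lemm}
\label{majority}
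Let $\mu$ be a finitely supported probability measure on $X$.
There is $z\in X$ such that, for every $q\in X$,
$$\mu\{x\mid d(q,x)<d(z,x)\}\le\frac{n}{n+1}.$$
\end{lemm}
\begin{proof}
Let $K$ be a closed ball containing the support of $\mu$.
Suppose that for every $z\in K$ some $q$ violates the inequality.
After projecting to $K$, we may assume $q\in K$.
The same $q$ then works in a neighborhood of $z$.
So there are a finite open covering $(U_j)$ of $K$ of multiplicity at most $n+1$ and points $q_j\in K$ such that
$$E_j(z)=\{x\mid d(q_j,x)<d(z,x)\}$$
has measure greater than $n/(n+1)$ for every $z\in U_j$.

Let $\phi=(\phi_j)$ be a partition of unity subordinate to this covering.
By Brouwer's theorem, the self-map $w\mapsto\phi(\mathrm{bar}(w))$ of the simplex of probability vectors has a fixed point $w$.
Set $z=\mathrm{bar}(w)$.
If $w_j>0$, then $z\in U_j$.
There are at most $n+1$ such indices, so the corresponding sets $E_j(z)$ have a common point $x$.
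Now (\ref{jensen}) gives $d(z,x)<d(z,x)$, which is absurd.
\end{proof}

\begin{prop}
\label{selection}
There are an integer $m\geq 1$ and a constant $c\in(0,1]$, depending only on $n$ and the list in Definition \ref{localtype}, with the following property.
For every finitely supported probability measure $\mu$ on $X$, there are $z\in X$ and sets $A_1,\ldots,A_m$ with $\mu(A_i)\geq c$ such that every tuple in $A_1\times\cdots\times A_m$ surrounds $z$.
\end{prop}
\begin{proof}
There is a probability measure $\mu'\le 2\mu$ with rational weights.
So, at the cost of halving $c$, we may assume that $\mu$ has rational weights.
Let $z$ be as in Lemma \ref{majority}.
Let $\Omega$ be the union of $\Sigma_z$ and an isolated point $*$.
Define $\dir\colon X\rightarrow\Omega$ by sending $z$ to $*$ and every other point to its direction at $z$.
For $v\in\Sigma_z$, set
$$R_v=\{*\}\cup\{u\in\Sigma_z\mid\angle(u,v)\geq\pi/2\}.$$
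By Lemma \ref{semialg}, this is one of finitely many semialgebraic families.

Let $q\neq z$ lie on a geodesic with direction $v$, sufficiently close to $z$.
By the first variation formula \cite[II.3.6]{BH}, we have $d(q,x)<d(z,x)$ for every $x$ in the support of $\mu$ with $\dir(x)\notin R_v$.
Hence $\mu(\dir^{-1}(R_v))\geq 1/(n+1)$ for all $v$.

Let $E\subset\Omega^m$ be the set of tuples which meet every $R_v$.
It is semialgebraic.
By Theorem \ref{cited} (i), we can choose $m$ so that $E$ has measure at least $1/2$ for $(\dir_*\mu)^{\otimes m}$.
By Theorem \ref{cited} (ii), $E$ contains a product of sets $B_i$ of measure at least $c$.
Set $A_i=\dir^{-1}(B_i)$.

Let $x_i\in A_i$ and $q\neq z$.
Some $\dir(x_i)$ belongs to $R_{\dir(q)}$, so either $x_i=z$ or $\angle_z(q,x_i)\geq\pi/2$.
In both cases $d(q,x_i)^2\geq d(z,x_i)^2+d(z,q)^2$, by the $\mathrm{CAT}(0)$ law of cosines.
For $q=z$ there is nothing to check.
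\end{proof}

We fix $m$ and $c$ as in the proposition, and set
$$\kappa=2m/c^m,\qquad k_0=\lceil 2\sqrt\kappa\,\rceil.$$

\section{Extremal Markov Chains}
In this section, $A$ is an $S$-matrix on a finite set $V\subset\Gamma$.
For $0\le\lambda\le 1/2$, set
$$a(\lambda)=\max\{\langle A\psi,\psi\rangle\mid\psi\geq 0,\ \|\psi\|_{2-\lambda}=1\}.$$
The function $a$ is continuous, and $0<a(\lambda)\le a(0)=\|A\|$.

\subsection{The Spectral Gap}
Fix $0<\lambda\le 1/2$ and a maximizer $\psi$.
Write $p=2-\lambda$ and $a=a(\lambda)$.
On the support of $\psi$, define
$$\pi(x)=\psi(x)^p,\qquad P(x,y)=\frac{A(x,y)\psi(y)}{a\,\psi(x)^{p-1}}.$$

\begin{lemm}
\label{chain}
\begin{enumerate}[(i)]
\item $P$ is a Markov kernel, reversible for the probability measure $\pi$.
\item On the orthogonal complement of the constants in $L^2(\pi)$, the spectrum of $P$ lies in $[0,1-\lambda]$.
\item Let $(Y_i)_{i\geq 0}$ be the stationary chain, and let $s\geq 1$.
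Then
$$a^s\,\mathbb P(Y_0=x_0,\ldots,Y_s=x_s)\le\psi(x_0)\psi(x_s)\prod_{i=1}^sA(x_{i-1},x_i).$$
\end{enumerate}
\end{lemm}
\begin{proof}
(i) The Lagrange condition on the support of $\psi$ says that $A\psi$ is a multiple of $\psi^{p-1}$.
Pairing with $\psi$ shows that the multiplier is $a$.
So $P$ is a Markov kernel, and $\pi(x)P(x,y)=\psi(x)A(x,y)\psi(y)/a$ is symmetric.

(ii) Let $u$ be a real function with mean zero for $\pi$.
We have $\langle Pu,u\rangle_\pi=\langle A(\psi u),\psi u\rangle/a\geq 0$.
For $\psi_\varepsilon=\psi(1+\varepsilon u)$ with $\varepsilon$ small, we have
\begin{align*}
\langle A\psi_\varepsilon,\psi_\varepsilon\rangle&=a\bigl(1+\varepsilon^2\langle Pu,u\rangle_\pi\bigr),\\
\|\psi_\varepsilon\|_p^2&=1+(p-1)\varepsilon^2\langle u,u\rangle_\pi+O(\varepsilon^3).
\end{align*}
Since $\psi$ is a maximizer, it follows that $\langle Pu,u\rangle_\pi\le(1-\lambda)\langle u,u\rangle_\pi$.

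(iii) The left-hand side is the right-hand side multiplied by $\prod_{0<i<s}\psi(x_i)^{\lambda}$, and $\psi\le 1$.
\end{proof}

We apply Proposition \ref{selection} to the image of $\pi$ under $x\mapsto xo$, and pull the sets back to the support of $\psi$.
This gives $z\in X$ and sets $A_1,\ldots,A_m$ with $\pi(A_i)\geq c$, such that every tuple in their product surrounds $z$.

\begin{lemm}
\label{visit}
Let $b\geq 1$ and $k\geq k_0$ be integers with $bk^2\lambda\geq 2\kappa$.
\begin{enumerate}[(i)]
\item There are times $bk\le s_1<\cdots<s_m\le 2mbk$ such that
$$\mathbb P(Y_{s_i}\in A_i\text{ for all }i)\geq\tfrac12c^m5^{-mk}.$$
\item The set of $x$ such that $xS^{2mbk}$ meets every $A_i$ has $\pi$-measure at least $3/4$.
\end{enumerate}
\end{lemm}
\begin{proof}
Set $\theta=1-\kappa/k^2\geq 3/4$.
Since $(1-\lambda)^b\le e^{-2\kappa/k^2}\le\theta$, the spectrum of $P^b$ on the complement of the constants lies in $[0,\theta]$.
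Let $T_k$ be the Chebyshev polynomial of degree $k$, and set
$$h(y)=y^k\,\frac{T_k(y/\theta)}{T_k(1/\theta)}=\sum_{j=k}^{2k}h_jy^j.$$
The polynomial $T_k$ is convex on $[1,\infty)$, with $T_k(1)=1$ and $T_k'(1)=k^2$.
So $T_k(1/\theta)\geq 1+\kappa$.
Thus $h(1)=1$ and $|h|\le 1/(1+\kappa)$ on $[0,\theta]$.
If $\Pi$ is the projection onto the constants, we obtain
$$\|h(P^b)\|\le 1,\qquad\|h(P^b)-\Pi\|\le 1/\kappa.$$
By the three-term recurrence, the absolute values of the coefficients of $T_k$ have sum at most $(1+\sqrt2)^k$.
Hence $\sum_j|h_j|\le 5^k$.

Let $M_i$ be multiplication by the indicator function of $A_i$, and set
$$\Phi=h(P^b)M_1\,h(P^b)M_2\cdots h(P^b)M_m\mathbf 1.$$
Replacing every $h(P^b)$ by $\Pi$ gives the constant $\beta=\prod_i\pi(A_i)\geq c^m$.
Replacing them one at a time, we get
$$\|\Phi-\beta\|_{L^2(\pi)}\le m/\kappa\le\beta/2.$$
So $\Phi$ has mean at least $c^m/2$, and $\pi(\Phi=0)\le 1/4$.
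On the other hand,
$$\Phi(x)=\sum_{k\le j_1,\ldots,j_m\le 2k}h_{j_1}\cdots h_{j_m}\,\mathbb P\bigl(Y_{b(j_1+\cdots+j_i)}\in A_i\text{ for all }i\bigm|Y_0=x\bigr).$$
Taking the mean proves (i).
If $\Phi(x)\neq 0$, then one of these probabilities is positive, which proves (ii).
\end{proof}

\subsection{The Entropy of the Maximizer}
We write $\Ent(\pi)=-\sum_x\pi(x)\log\pi(x)$.
The next proposition uses the group action in place of a bound on the volume growth of $X$.

\begin{prop}
\label{entropy}
We have $\Ent(\pi)\le C(\lambda^{-1/2}H+\ell)$.
\end{prop}
\begin{proof}
Take $b=1$ and $k=\lceil(2\kappa/\lambda)^{1/2}\rceil\geq k_0$, and let $U$ be the set in Lemma \ref{visit} (ii).
For each $x\in U$, there are $g_1,\ldots,g_m\in S^{2mk}$ such that $(xg_1,\ldots,xg_m)$ surrounds $z$.
By Lemma \ref{count},
$$|U|\le e^{2m^2kH}\,\nu\bigl(1+(4mkr)^2\bigr)^m.$$
Hence $\log|U|\le C(kH+\ell)$.

Let $\rho(x)$ be the least $j\geq 0$ with $x\in US^j$.
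It is finite on the support of $\pi$, because the spectral gap makes the chain irreducible.
Since $|\rho(Y_0)-\rho(Y_1)|\le 1$, Lemma \ref{chain} (ii) shows that the variance of $\rho$ is at most $1/(2\lambda)$.
As $\rho$ vanishes on a set of measure at least $3/4$, the variance is at least $\frac34(\mathbb E\rho)^2$.
So $\mathbb E\rho\le\lambda^{-1/2}$.

The weights $w(x)=(2|U|)^{-1}(2e^H)^{-\rho(x)}$ have sum at most $1$.
By Gibbs' inequality,
$$\Ent(\pi)\le\mathbb E\log(1/w)=\log(2|U|)+(H+\log 2)\,\mathbb E\rho.$$
This gives the proposition.
\end{proof}

\begin{prop}
\label{profile}
For $0<\lambda\le 1/2$, we have
$$\log\frac{a(0)}{a(\lambda)}\le C(\lambda^{1/2}H+\lambda\ell).$$
\end{prop}
\begin{proof}
First let $\lambda\le 1/4$, and keep the notation above.
Set $p'=2-2\lambda$ and $\eta=1/p'-1/p\le\lambda/2$.
The function $\psi'=\pi^{1/p'}=\psi\pi^\eta$ has $\ell^{p'}$-norm $1$.
By Jensen's inequality,
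$$a(2\lambda)\geq\langle A\psi',\psi'\rangle=a(\lambda)\,\mathbb E\bigl[\pi(Y_0)^\eta\pi(Y_1)^\eta\bigr]\geq a(\lambda)\,e^{-\lambda\Ent(\pi)}.$$
So Proposition \ref{entropy} gives
$$\log\frac{a(\lambda)}{a(2\lambda)}\le C(\lambda^{1/2}H+\lambda\ell).$$
For a general $\lambda$, we apply this to $2^{-j}\lambda$ for $j\geq 1$ and sum, using the continuity of $a$ at $0$.
\end{proof}

\section{Norms of Convolution Operators}
Let $f$ be normalized, and let $\Delta$ be as in Section \ref{operators}.

\begin{prop}
\label{key}
Let $A$ be the restriction of the kernel $f(x^{-1}y)$ to a non-empty finite set $V$.
Let $b\geq 1$ and $k\geq k_0$ be integers, and set $\lambda=2\kappa/(bk^2)\le 1/2$.
Then
$$\Delta(bk)\le C\Bigl(bk\log\frac1{a(\lambda)}+k+\log b+\ell\Bigr).$$
\end{prop}
\begin{proof}
Let $\psi$ and $z$ be as in the previous section.
Let $s_1,\ldots,s_m$ be the times in Lemma \ref{visit} (i), and write $s=s_m$.
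For $x,y\in\Gamma$, define
$$F(x,y)=\sum\ \prod_{i=1}^sf(x_{i-1}^{-1}x_i),$$
where the sum runs over the paths $x=x_0,\ldots,x_s=y$ in $\Gamma$ such that $(x_{s_1},\ldots,x_{s_m})$ surrounds $z$.

Set $Q=\nu(1+s^2r^2)^m$.
By Lemma \ref{count}, a fixed sequence of increments in $S$ gives such a path for at most $Q$ starting points.
Hence, for every $g\in\Gamma$,
$$\sum_xF(x,xg)\le Q\,f^{*s}(g).$$
We also have $F(x,xg)\le f^{*s}(g)$.
Therefore
$$\sum_{x,y}F(x,y)^2\le Q\,\|f^{*s}\|_2^2.$$
Since $\|\psi\|_2\le 1$, Lemma \ref{chain} (iii) and the Cauchy--Schwarz inequality give
$$\tfrac12c^m5^{-mk}\,a(\lambda)^s\le\sum_{x,y}\psi(x)F(x,y)\psi(y)\le Q^{1/2}e^{-\Delta(s)}.$$
Finally, $bk\le s\le 2mbk$, $a(\lambda)\le 1$ and $\log Q\le C(k+\log b+\ell)$.
The proposition follows by taking logarithms.
\end{proof}

We combine this with two different lower bounds for $a(\lambda)$.

\begin{coro}
\label{twobounds}
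Let $b,t\geq 1$ and $k\geq k_0$ be integers.
Then
\begin{align}
\Delta(bk)&\le C\bigl(b^{1/2}H+k+\ell\bigr),\label{first}\\
\Delta(k)&\le C\Bigl(\frac kt\bigl(\Delta(t)-\Delta(t/2)\bigr)+\frac tkH+k+\ell\Bigr).\label{increment}
\end{align}
\end{coro}
\begin{proof}
For (\ref{first}), insert Proposition \ref{profile} into Proposition \ref{key}, and let $V$ exhaust $\Gamma$, so that $a(0)$ tends to $1$.
The term $\log b$ is absorbed by $b^{1/2}H$.

For (\ref{increment}), take $b=1$ and $V=S^t$, and use the test function $\varphi=f^{*t}$.
We have
$$\langle A\varphi,\varphi\rangle=f^{*(2t+1)}(1)=e^{-2\Delta(t+1/2)}.$$
By H\"older's inequality, $\|\varphi\|_{2-\lambda}^2\le|V|^{\lambda}\|\varphi\|_2^2\le e^{\lambda tH-2\Delta(t)}$.
Using the concavity of $\Delta$, we get
$$\log\frac1{a(\lambda)}\le 2\bigl(\Delta(t+\tfrac12)-\Delta(t)\bigr)+\lambda tH\le\frac2t\bigl(\Delta(t)-\Delta(t/2)\bigr)+\frac{2\kappa tH}{k^2}.$$
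Now apply Proposition \ref{key}.
\end{proof}

\begin{theo}
\label{normalized}
For every normalized function, $\Delta(1)\le C(H/\log H+\ell)$.
\end{theo}
\begin{proof}
Let $J=\lfloor\frac12\log_2H\rfloor$.
Since $H\geq 4$, we have $J\geq\frac14\log H$.
Throughout the proof, $t$ is one of $2,4,\ldots,2^J$, so that $t\le H^{1/2}$.
Apply (\ref{first}) with $b=1$ and $k=k_0t$.
This allows us to fix $C_1\geq 1$ such that (\ref{increment}) holds with the constant $C_1$ and
\begin{equation}
\label{crude}
\Delta(t)\le C_1(H+\ell).
\end{equation}
Set $M=4C_1k_0$ and $K=32C_1M$.
Suppose, for a contradiction, that
$$\Delta(1)>K(H/\log H+\ell).$$
Then $C_1\ell\le\Delta(t)/4$, and (\ref{crude}) gives $\Delta(t)\le 2C_1H$.

Take $k=\lceil MtH/\Delta(t)\rceil$.
Then $k_0t\le k\le 2MtH/\Delta(t)$, and
$$C_1\frac tkH\le\frac{C_1}{M}\Delta(t)\le\frac{\Delta(t)}4.$$
Moreover, since $(\log H)^2\le 3H^{1/2}$, we have
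$$C_1k\le\frac{2C_1M}{K}H^{1/2}\log H\le\frac{H}{\log H}\le\frac{\Delta(t)}4.$$
So each of the last three terms of (\ref{increment}) contributes at most $\Delta(t)/4$.
As $\Delta(t)\le\Delta(k)$, we conclude that
$$\Delta(t)^2\le 8C_1MH\bigl(\Delta(t)-\Delta(t/2)\bigr).$$
Consequently,
$$\frac1{\Delta(t/2)}-\frac1{\Delta(t)}\geq\frac{\Delta(t)-\Delta(t/2)}{\Delta(t)^2}\geq\frac1{8C_1MH}.$$
Summing over the $J$ values of $t$ gives
$$\Delta(1)\le 8C_1MH/J\le KH/\log H,$$
contrary to our assumption.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be a function as in the theorem.
Replacing $u$ by $|u|$ does not decrease the operator norm.
So we may assume that $u\geq 0$ and $\|u\|_{\op}=1$.
The function $f=u^**u$ is normalized, with $S$ equal to its support, $H=2\log N$ and displacement at most $2r$.
We have
$$e^{-\Delta(1)}=\|u^**u\|_2\le\|u\|_2.$$
Thus $\|u\|_{\op}\le e^{\Delta(1)}\|u\|_2$, and Theorem \ref{normalized} gives the result.
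\end{proof}

\begin{rema}
Let $E,E'\subset\Gamma$ be non-empty finite sets, and let $K_E$ be the constant of Theorem \ref{main} for functions supported in $E$.
Applying the theorem to indicator functions, we obtain $|EE'|\geq K_E^{-2}|E||E'|$.
\end{rema}

\begin{proof}[Proof of Theorem \ref{second}]
(i) The function $f=\mu*\mu/\|\mu\|_{\op}^2$ is normalized, with $H=2\log N$ and displacement at most $2r$.
Apply (\ref{first}) with $b=\lceil t^{2/3}\rceil$ and $k=k_0\lceil t^{1/3}\rceil$.
Since $bk\geq t$, we get $\Delta(t)\le C(t^{1/3}H+\ell)$.
The assertion follows from
$$\frac{\mu^{*2t}(1)}{\|\mu\|_{\op}^{2t}}=\int_0^1y^t\,d\sigma(y)\geq\int_0^1y^{2t}\,d\sigma(y)=e^{-2\Delta(t)}.$$

(ii) Exactness passes to directed unions, so we may assume that $\Gamma$ is finitely generated.
Let $S$ be any finite symmetric generating set containing $1$.
A graph of bounded degree is {\it uniformly locally amenable} if for every $\delta>0$ there is $B$ with the following property: every non-empty finite subgraph $G$ has a non-empty set $W$ of at most $B$ vertices such that at most $\delta|W|$ edges of $G$ leave $W$ (cf.\ \cite{BNSWW}).
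By Elek's theorem \cite{Elek}, such a graph has property A, and for a Cayley graph property A is equivalent to exactness of the group \cite{Ozawa}.
So it suffices to check this condition for the Cayley graph of $(\Gamma,S)$.

Let $G$ be a non-empty finite subgraph with combinatorial Laplacian $L$.
Then $A=1-L/(2|S|)$ is an $S$-matrix with $a(0)=1$.
Let $\varepsilon>0$.
By Proposition \ref{profile}, we can choose $\lambda$, independently of $G$, with $a(\lambda)\geq 1-\varepsilon$.
By Proposition \ref{entropy}, we then have $\Ent(\pi)\le E$ for some $E>0$ independent of $G$.

Extend $\pi$ by zero to all vertices of $G$.
Since $\sqrt\pi\geq\psi$, we have $\langle A\sqrt\pi,\sqrt\pi\rangle\geq 1-\varepsilon$, that is, $\langle L\sqrt\pi,\sqrt\pi\rangle\le 2|S|\varepsilon$.
The Cauchy--Schwarz inequality gives
$$\sum_{\{x,y\}\text{ an edge of }G}|\pi(x)-\pi(y)|\le 2|S|\sqrt\varepsilon.$$
Set $\tau=e^{-2E}/2$.
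By Markov's inequality, the vertices with $\pi(x)\geq 2\tau$ carry at least half of the mass.
For $y\geq\tau$, let $W_y=\{x\mid\pi(x)>y\}$, and let $\partial W_y$ be the set of edges of $G$ leaving $W_y$.
Then
$$\int_\tau^\infty|W_y|\,dy\geq\frac14,\qquad\int_\tau^\infty|\partial W_y|\,dy\le 2|S|\sqrt\varepsilon.$$
So some non-empty $W_y$ satisfies $|\partial W_y|\le 8|S|\sqrt\varepsilon\,|W_y|$.
It has at most $1/\tau$ vertices, and this bound does not depend on $G$.
Since $\varepsilon$ is arbitrary, the Cayley graph is uniformly locally amenable.
\end{proof}

\end{document}
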